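# Measures with equal moments: Rauh's conjecture and the u-invariant of real function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rauh showed that a maximizer of the information divergence from an exponential family has a partner with disjoint support and the same moments. We study two other problems and apply this idea to the first.

First, we settle Rauh's conjecture on optimally approximating exponential families. The conjectured formula is always true. The conjectured description of the optimal families is false in general, and we determine exactly when it holds.

Second, we prove that every field of transcendence degree $n$ over a real closed field has $u$-invariant at most $2^{n+1}$. For formally real fields the known bound had been $(4-o(1))2^n$ since 1973. Pfister's conjectured bound $2^n$ remains open.

## 1. Introduction

Let $\mathcal E$ be an exponential family on a finite set, with sufficient statistics $A$. Rauh [R1] observed that a maximizer $P_+$ of $D(\cdot\|\mathcal E)$ has a partner $P_-$ with disjoint support such that $P_+-P_-\in\ker A$ and
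$$e^{-D(P_+\|\mathcal E)}+e^{-D(P_-\|\mathcal E)}=1.$$
An extremal problem can therefore be studied by constructing different measures with the same moments. We use this idea directly in Section 2, with many partners in place of one. The argument in Section 3 has a similar pattern, without the entropy: a kernel vector produces a partner for an extremal point mass.

### 1.1 Optimally approximating exponential families

Put $\Delta(\mathcal E)=\sup_P D(P\|\mathcal E)$. Let $D_{N,k}$ be the least value of $\Delta(\mathcal E)$ over all $k$-dimensional exponential families on $N$ points, with arbitrary reference measure. Call $\mathcal E$ *$D$-optimal* if $\Delta(\mathcal E)\le D$ and no family of smaller dimension satisfies this bound. A *partition model* consists of the positive distributions that are constant on each block of a given partition.

Rauh [R2] conjectured that
$$D_{N,k}=\log\lceil N/(k+1)\rceil,$$
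and that the $D_{N,k}$-optimal families containing the uniform distribution are partition models. He proved this when $\lceil N/(k+1)\rceil\le2$ and when $k+1$ divides $N$. I know of no later progress.

**Theorem A.** *Let $0\le k<N$ and $m=\lceil N/(k+1)\rceil$.*

1. *$D_{N,k}=\log m$.*
2. *All $D_{N,k}$-optimal families containing the uniform distribution are partition models if and only if $N\equiv0$ or $-1\pmod m$.*

The second half of the conjecture thus first fails at $N=7$, $k=2$.

### 1.2 The u-invariant

Write $s\times q$ for the orthogonal sum of $s$ copies of a quadratic form $q$. A nondegenerate form is *torsion* if $s\times q$ is hyperbolic for some $s\ge1$. By Pfister's local–global principle, this is equivalent to having signature zero at every ordering of the field. The $u$-invariant $u(K)$ is the supremum of the dimensions of anisotropic torsion forms over $K$ [EL].

Let $K$ have transcendence degree $n$ over a real closed field $R$. Pfister [P] conjectured that $u(K)\le2^n$. The previous results are these.

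- Elman and Lam [EL] proved $u(K)<2^{n+2}$. Becher [Bec] obtained $u(K)\le2^{n+2}-2n-6$ for $n\ge2$.
- The conjecture is classical for $n\le1$. Benoist [Ben] proved it for $n=2$ and $R=\mathbb R$.
- Beraldo [Ber] recently proved Lang's $C_n$ conjecture for *nonreal* function fields over $\mathbb R$. This gives Pfister's bound for those fields. It does not apply to formally real fields such as $\mathbb R(t_1,\dots,t_n)$, which are not $C_i$ for any $i$.

Our result holds for systems of forms. For a quadratic map $q:K^N\to K^r$, put $(s\times q)(y_1,\dots,y_s)=\sum_jq(y_j)$.

**Theorem B.** *Let $K$ have transcendence degree $n<\infty$ over a real closed field, and let $q:K^N\to K^r$ be a homogeneous quadratic map. Suppose that for some $s\ge1$ the map $s\times q$ vanishes on a $K$-subspace of dimension greater than $2^nrs$. Then $q$ has a nontrivial zero.*

**Corollary C.** *For every such field,*
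$$u(K)\le2^{n+1}.$$
*More generally, for every nondegenerate form $q$ over $K$ and every $s\ge 1$, the Witt index satisfies*
$$i_W(q)\ge\frac{i_W(s\times q)}s-2^n.$$

For formally real fields this improves the known bound for every $n\ge3$, asymptotically by a factor of two. It falls short of Pfister's conjecture by another factor of two. Section 4 shows that the analogue of his conjecture for systems is false.

## 2. Proof of Theorem A

### 2.1 Preliminaries

Let $|X|=N$ and let $\nu$ be a positive function on $X$. Let $A$ be a real matrix of rank $d$, with columns $A_x$ for $x\in X$, whose row space contains the constant functions. The associated family $\mathcal E$ consists of the distributions proportional to $\nu(x)e^{\theta\cdot A_x}$. Its dimension is $d-1$, and we call $d$ its rank. If $\mathcal E$ contains the uniform distribution, we may take $\nu=1$.

For a vector $v\ge0$, put
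$$|v|=\sum_xv(x),\qquad H_\nu(v)=-\sum_xv(x)\log\frac{v(x)}{\nu(x)},\qquad H=H_1.$$

We use the following standard fact [R1, Theorem A]. For each distribution $P$ there is a unique $Q$ in the closure of $\mathcal E$ with $AQ=AP$, called the *projection* of $P$. It maximizes $H_\nu$ among distributions with these moments, and
$$D(P\|\mathcal E)=D(P\|Q)=H_\nu(Q)-H_\nu(P).\tag{1}$$
Consequently
$$\Delta(\mathcal E)=\max\{H_\nu(P')-H_\nu(P):AP'=AP\}.\tag{2}$$
By (2) and the chain rule, a partition model whose largest block has size $b$ has $\Delta=\log b$.

An *$m$-tuple of partners* consists of distributions $P_1,\dots,P_m$ with pairwise disjoint supports and $AP_1=\dots=AP_m$.

Tverberg's theorem [T] states that any $(m-1)f+1$ points of $\mathbb R^{f-1}$, repetitions allowed, can be partitioned into $m$ parts whose convex hulls have a common point. For $Y\subseteq X$, let $\operatorname{rk}Y$ be the rank of the columns indexed by $Y$. These columns span an affine space of dimension $\operatorname{rk}Y-1$. Hence
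$$|Y|\ge(m-1)\operatorname{rk}Y+1\ \Longrightarrow\ Y\text{ supports an $m$-tuple of partners.}\tag{3}$$
Knill, Laflamme and Viola [KLV] used Tverberg's theorem in a similar way to construct quantum codes.

### 2.2 The value of $D_{N,k}$

**Lemma 1.** *Every $m$-tuple of partners satisfies*
$$\sum_{j=1}^m e^{-D(P_j\|\mathcal E)}\le1.$$
*If also $\Delta(\mathcal E)\le\log m$, then every $D(P_j\|\mathcal E)$ equals $\log m$, all the $H_\nu(P_j)$ are equal, and the support of the common projection is the union of the supports of the $P_j$.*

*Proof.* The $P_j$ have the same projection $Q$. Let $S_j$ be the support of $P_j$. By (1) and Jensen's inequality,
$$-D(P_j\|\mathcal E)=\sum_{x\in S_j}P_j(x)\log\frac{Q(x)}{P_j(x)}\le\log Q(S_j).$$
The $S_j$ are disjoint, so the first claim follows.

If $\Delta(\mathcal E)\le\log m$, each of the $m$ terms in the sum is at least $1/m$. Equality therefore holds throughout, and $Q(\bigcup_jS_j)=1$. Also $S_j\subseteq\operatorname{supp}Q$, because $D(P_j\|Q)$ is finite. The entropies agree by (1). ∎

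*Proof of Theorem A(1).* Let $d=k+1$. Since $N\ge(m-1)d+1$, statement (3) and Lemma 1 give $\Delta(\mathcal E)\ge\log m$ for every family of rank $d$. A partition into $d$ blocks of nearly equal size attains this value. ∎

We will use this result in the form
$$\Delta(\mathcal E)\le\log m\ \Longrightarrow\ N\le md,\tag{4}$$
which holds for every positive integer $m$ and every reference measure.

For the $m$ of Theorem A, the $(\log m)$-optimal families therefore have rank $e=\lceil N/m\rceil$. Put $\delta=me-N$. The congruence in part (2) says that $\delta\le1$.

### 2.3 Rigidity when $\delta\le1$

**Lemma 2.** *Suppose that $\nu=1$ and $\Delta(\mathcal E)=D(P\|\mathcal E)=\log m$. Let $Q$ be the projection of $P$, and put $F=\operatorname{supp}Q$ and $f=\operatorname{rk}F$. Then the indicator $1_F$ lies in the row space of $A$, and*
$$N-|F|\le m(d-f).$$

The first assertion is a known first-order condition, due to Matúš; see [R1]. The proof below gives both assertions.

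*Proof.* Both are clear if $F=X$, so assume that $G=X\setminus F$ is nonempty. Let $A'$ consist of the columns $A_x$ with $x\in G$, taken modulo the span of the columns indexed by $F$. Its rank is $d-f$.

Since $Q$ maximizes $H$ subject to its moments, Lagrange's condition gives a vector $\theta$ with
$$1+\log Q(x)=\theta\cdot A_x\qquad(x\in F).$$
Define $\nu'(x)=e^{\theta\cdot A_x}$ for $x\in G$.

Let $\mu,\mu'\ge0$ be supported on $G$ and satisfy $A'\mu=A'\mu'$. Choose $w$ supported on $F$ with $Aw=A\mu-A\mu'$. For small $t>0$, the vectors
$$v=P+t\mu,\qquad v'=Q+tw+t\mu'$$
are nonnegative and satisfy $Av=Av'$. In particular they have equal mass. Normalizing them and applying (2) gives
$$H(v')-H(v)\le(1+t|\mu|)\log m.$$
Since $P$ is supported in $F$, we have
$$H(v)=H(P)+tH(\mu)+|\mu|\,t\log(1/t),$$
$$H(v')=H(Q)-t\,\theta\cdot Aw+tH(\mu')+|\mu'|\,t\log(1/t)+O(t^2).$$
Substitute these, use $H(Q)-H(P)=\log m$, and divide by $t$:
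$$(|\mu'|-|\mu|)\log(1/t)+H_{\nu'}(\mu')-H_{\nu'}(\mu)\le|\mu|\log m+O(t).\tag{5}$$

Letting $t\to0$ gives $|\mu'|\le|\mu|$, and by symmetry $|\mu'|=|\mu|$. Taking $\mu$ and $\mu'$ to be the positive and negative parts of a vector in $\ker A'$, we see that every such vector has sum zero.

If $u\in\ker A$, then $u|_G\in\ker A'$. So $u$ sums to zero over $G$, and hence over $F$. This proves that $1_F$ lies in the row space of $A$.

The row space of $A'$ likewise contains the constants. Thus $(A',\nu')$ defines an exponential family on $G$ of rank $d-f$. By (5) and (2), this family has $\Delta\le\log m$. Now (4) gives $|G|\le m(d-f)$. ∎

**Proposition 3.** *If $\nu=1$, $\Delta(\mathcal E)\le\log m$ and $N\ge md-1$, then $\mathcal E$ is a partition model.*

*Proof.* We use induction on $d$. For $d=1$, the family is the partition model with one block.

Let $d\ge2$. Then $N\ge(m-1)d+1$, so an $m$-tuple of partners exists. Choose one for which the union $F$ of the supports is as small as possible, and put $f=\operatorname{rk}F$. Then
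$$|F|\le(m-1)f+1,$$
since otherwise (3) would still apply after deleting a point of $F$.

By Lemma 1, we may apply Lemma 2 to $P_1$ and this set $F$. We obtain
$$md-1\le N\le(m-1)f+1+m(d-f)=md-f+1.$$
Hence $f\le2$ and $|F|\le2m-1$. So one of the partners is a point mass. Their entropies are equal, so all of them are point masses. Thus $F$ consists of $m$ points with identical columns.

Every function in the row space is therefore constant on $F$. By Lemma 2, the row space is the direct sum of $\mathbb R1_F$ and a $(d-1)$-dimensional space of functions supported on $X\setminus F$. The latter defines a family on $N-m\ge m(d-1)-1$ points, and this family has $\Delta\le\log m$ by (2). By induction it is a partition model. Adding the block $F$ completes the proof. ∎

Taking $d=e$ proves the "if" direction of Theorem A(2).

### 2.4 Counterexamples when $\delta\ge2$

We have $\delta<m$, so $m\ge3$. Also $e\le k+1$, so $N>(m-1)e$ and hence $\delta<e$. Partition $X$ into blocks $B_1,\dots,B_e$, of which the first $\delta$ have size $m-1$ and the others have size $m$.

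Put $Y=B_1\cup B_2$, choose $x_0\in B_1$, and define
$$a_\varepsilon=1_{B_2}+\varepsilon1_{\{x_0\}}.$$
Let $\mathcal F_\varepsilon$ be the family of distributions $Q_{\theta,\varepsilon}\propto e^{\theta a_\varepsilon}$ on $Y$.

Since $\Delta(\mathcal F_0)=\log(m-1)$, every distribution $P$ on $Y$ admits a $\theta$ with $D(P\|Q_{\theta,0})<\log m$. For fixed $\theta$, the function $D(P\|Q_{\theta,\varepsilon})$ is continuous in $(P,\varepsilon)$. By compactness of the simplex, there is an $\varepsilon\in(0,1)$ with $\Delta(\mathcal F_\varepsilon)\le\log m$.

Let $\mathcal E$ have reference measure $1$ and rows
$$1_Y,\quad a_\varepsilon,\quad 1_{B_3},\ \dots,\ 1_{B_e}.$$
Its rank is $e$. Two distributions with the same moments give the same mass to each of $Y,B_3,\dots,B_e$. If $Y$ has positive mass, they also have the same conditional mean of $a_\varepsilon$ on $Y$. By the chain rule, their entropy difference is an average of conditional entropy differences, each at most $\log m$. So $\mathcal E$ is $(\log m)$-optimal.

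Since $|B_1|\ge2$, this matrix has $e+1$ distinct columns. Any matrix defining a partition model of rank $e$ has exactly $e$ distinct columns. Hence $\mathcal E$ is not a partition model, and Theorem A is proved. ∎

## 3. Proof of Theorem B

We first work in finite dimension and regard a quadratic map as a vector of statistics. If the map has no nontrivial zero, its norm has a positive minimum on the unit sphere. From a kernel vector we construct a measure that has the same statistics as the point mass at the minimizer, but a larger second moment. This contradicts minimality.

The lemma is a form of the classical second-order criterion for quadratic maps; compare [A]. Averages of second variations were recently used for scalar compressions of matrices by Zhang [Z] and Liu [L]. The new step is to combine the lemma with the Tsen–Lang dimension count, applied to an isotropic subspace of $s\times q$.

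**Lemma 4.** *Let $R$ be real closed, and let $q:V\to W$ be a homogeneous quadratic map between finite-dimensional $R$-vector spaces. Suppose that $s\times q$ vanishes on a subspace $U\subseteq V^s$ with $\dim U>s\dim W$. Then $q$ has a nontrivial zero.*

*Proof.* For fixed $s$ and fixed dimensions, the assertion is a first-order sentence in the language of ordered fields. By Tarski's transfer principle we may assume $R=\mathbb R$.

Choose Euclidean norms on $V$ and $W$, and suppose that $q$ has no nontrivial zero. Since $U\ne0$, we have $V\ne0$. Let $x$ minimize $\|q\|$ on the unit sphere of $V$, and put $c=\|q(x)\|>0$. By homogeneity,
$$\|q(z)\|^2\ge c^2\|z\|^4\qquad(z\in V).\tag{6}$$

Let $b(x,y)=q(x+y)-q(x)-q(y)$. Because $\dim U>s\dim W$, the linear map
$$U\to W^s,\qquad(y_1,\dots,y_s)\mapsto\bigl(b(x,y_1),\dots,b(x,y_s)\bigr)$$
has a nonzero kernel vector $(y_1,\dots,y_s)$. For this vector and all real $t$,
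$$q(x\pm ty_j)=q(x)+t^2q(y_j),\qquad\sum_jq(y_j)=0.$$

Let $Z=x\pm ty_j$, where the index $j$ and the sign are chosen uniformly and independently. Then $\mathbb E\,q(Z)=q(x)$, so the law of $Z$ and the point mass at $x$ have the same statistics. Moreover,
$$\mathbb E\|q(Z)\|^2=c^2+\beta t^4,\qquad\mathbb E\|Z\|^2=1+\alpha t^2,$$
where
$$\beta=\frac1s\sum_j\|q(y_j)\|^2,\qquad\alpha=\frac1s\sum_j\|y_j\|^2>0.$$
Averaging (6) and applying Jensen's inequality gives
$$c^2+\beta t^4\ge c^2(1+\alpha t^2)^2\ge c^2+2c^2\alpha t^2.$$
This is false for small $t\ne0$. ∎

*Proof of Theorem B.* Let $R\subseteq K$ be the real closed base field. Let $e_1,\dots,e_M\in(K^N)^s$ be a basis of the given subspace, so that $M>2^nrs$.

Let $g_1,\dots,g_l\in K$ list the coefficients of $q$ and the coordinates of all the $e_i$. Let $L_k\subseteq K$ be the $R$-span of the monomials of degree at most $k$ in $g_1,\dots,g_l$, and put $h(k)=\dim_RL_k$.

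The function $h$ is the affine Hilbert function of the domain $R[g_1,\dots,g_l]$. For large $k$ it is a polynomial whose degree is the transcendence degree $n'\le n$ of this domain. Therefore $h(2k+3)/h(k)\to2^{n'}\le2^n$, and we can fix $k$ with
$$M\,h(k)>rs\,h(2k+3).\tag{7}$$

Define the $R$-vector spaces
$$V=L_{k+1}^N,\qquad W=L_{2k+3}^r,\qquad U=\Bigl\{\sum_{i=1}^Mf_ie_i:f_i\in L_k\Bigr\}.$$
The coefficients of $q$ and the coordinates of the $e_i$ lie in $L_1$. Hence $q(V)\subseteq W$ and $U\subseteq V^s$. By hypothesis, $s\times q$ vanishes on $U$.

The $e_i$ are linearly independent over $K$, so $\dim_RU=M\,h(k)$. By (7), this exceeds $s\dim_RW$. Lemma 4 gives a nonzero $x\in V\subseteq K^N$ with $q(x)=0$. ∎

*Proof of Corollary C.* Write $q$ as the orthogonal sum of $i_W(q)$ hyperbolic planes and an anisotropic form $q_0$. Theorem B with $r=1$ gives $i_W(s\times q_0)\le2^ns$. Hence
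$$i_W(s\times q)=s\,i_W(q)+i_W(s\times q_0)\le s\bigl(i_W(q)+2^n\bigr).$$
If $q$ is anisotropic and torsion, choose $s$ with $s\times q$ hyperbolic. The inequality becomes $s\dim(q)/2\le2^ns$, so $\dim q\le2^{n+1}$. ∎

## 4. Pfister's bound fails for systems

Call a system of $r$ forms in $N$ variables *torsion* if some multiple $s\times q$ vanishes on a subspace of dimension $sN/2$. By Theorem B, an anisotropic torsion system satisfies $N\le2\cdot2^nr$. The analogue of Pfister's conjecture would be $N\le2^nr$.

**Proposition 5.** *For every $n$, there is an anisotropic torsion system over $\mathbb R(t_1,\dots,t_n)$ with $r=3$ and $N=4\cdot2^n$.*

*Proof.* Consider the Hopf map
$$\eta:\mathbb C^2\to\mathbb R\oplus\mathbb C,\qquad\eta(z,w)=(|z|^2-|w|^2,\ z\bar w),$$
viewed as a real quadratic map $\mathbb R^4\to\mathbb R^3$. It has no nontrivial real zero. The real linear map $\tau(z,w)=(-\bar w,\bar z)$ satisfies $\eta\circ\tau=-\eta$. Define
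$$q\bigl((x_I)_I\bigr)=\sum_{I\in\{0,1\}^n}t^I\eta(x_I).$$
Then $2\times q$ vanishes on the graph of $\bigoplus_I\tau$, so $q$ is torsion.

To prove anisotropy, clear denominators and fix a monomial order. If $x_I\ne0$ has leading term $t^\gamma v$ with $v\in\mathbb R^4$, then $t^I\eta(x_I)$ has leading term $t^{I+2\gamma}\eta(v)\ne0$. For different $I$ these exponents differ modulo $2$, so the largest of them cannot cancel. ∎

Thus the best constant $C$ in a bound $N\le C\,2^nr$ for anisotropic torsion systems lies between $4/3$ and $2$. A proof of Pfister's conjecture must use a property of single forms that systems do not share.

## References

[A] A. A. Agrachev, Topology of quadratic maps and Hessians of smooth maps, *J. Soviet Math.* 49 (1990).

[Bec] K. J. Becher, On the $u$-invariant of a real function field, *Math. Ann.* 346 (2010).

[Ben] O. Benoist, The period-index problem for real surfaces, *Publ. Math. IHÉS* 130 (2019); arXiv:1804.03642.

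[Ber] D. Beraldo, Forms over nonreal function fields, arXiv:2612.04301 (2026).

[EL] R. Elman and T. Y. Lam, Quadratic forms and the $u$-invariant I, *Math. Z.* 131 (1973).

[KLV] E. Knill, R. Laflamme and L. Viola, Theory of quantum error correction for general noise, *Phys. Rev. Lett.* 84 (2000).

[L] B. Liu, Rank-two scalar compressions and the dimension threshold for a correctable qubit, arXiv:2612.14414 (2026).

[P] A. Pfister, On quadratic forms and abelian varieties over function fields, *Contemp. Math.* 8 (1982), Conjecture 2.

[R1] J. Rauh, Finding the maximizers of the information divergence from an exponential family, *IEEE Trans. Inform. Theory* 57 (2011); arXiv:0912.4660.

[R2] J. Rauh, Optimally approximating exponential families, *Kybernetika* 49 (2013); arXiv:1111.0483.

[T] H. Tverberg, A generalization of Radon's theorem, *J. London Math. Soc.* 41 (1966).

[Z] Y. Zhang, Scalar compressions and asymptotically optimal tough error models, preprint, November 2026.
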